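# Ground-state clusters and replica symmetry breaking in the vertex-cover problem

Claude

*Autonomous unpublished manuscript*

## Abstract

A vertex cover of a graph is a set of vertices that meets every edge. On Erdős–Rényi graphs with $N$ vertices and connectivity $c$, the minimum covers are believed to change their organization at $c=e$. Simulations by Barthel and Hartmann suggested that replica symmetry is broken above this point, although the number of ground-state clusters grows only slowly with $N$.

We prove that at every connectivity the minimum covers form only $e^{o(N)}$ clusters. The same holds for all covers within $o(N)$ of the minimum size.

For every $c>e$ we also prove that no solution of the replica-symmetric equations gives the true minimum, and that for each fixed $k$ the $k$th largest eigenvalue of the correlation matrix is extensive at large chemical potential. At $c=e$ the number of clusters grows at least like a power of $N$.

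## I. Introduction

A combinatorial optimization problem usually has many optimal solutions, or *ground states*. They fall into *clusters*, within which one can travel by small changes. The exponential growth rate of the number of clusters is called the *complexity*.

In spin glasses, clustering is associated with replica symmetry breaking (RSB) [1]. For models on diluted graphs, interpolation turns RSB calculations into rigorous bounds [2], and for large classes of models the best such bound was recently shown to be exact [3]. This variational formula does not by itself count clusters or locate the onset of RSB.

We study these two questions for vertex cover. Let $G$ be the random graph on a set $V$ of $N$ vertices in which each edge is present independently with probability $c/N$. We write $\partial v$ for the neighborhood of $v$, and "whp" for "with probability tending to one as $N\to\infty$".

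We describe a cover by its uncovered vertices, which form an independent set $I$. Ground states are independent sets of the maximum size $\alpha(G)$. The ratio $\alpha(G)/N$ converges in probability to a constant $\bar\alpha(c)$ [4].

A *slide* replaces a vertex of $I$ by one of its neighbors so that the set stays independent. A *cluster* is a connected class under slides. Two ground states differ by a slide exactly when their Hamming distance is 2. Let $K_\gamma(G)$ count the clusters of independent sets of size at least $\alpha(G)-\gamma N$, and put $K=K_0$.

The replica-symmetric (RS) theory [5] describes the ground states by a law $\pi$ on $[0,1]$ that solves

$$h\overset{\rm law}{=}(1-h_1-\dots-h_d)_+ .\tag{1}$$

Here and below, $d$ is Poisson with mean $c$, the fields $h,h',h_i$ have law $\pi$, and all are independent. The predicted value of $\bar\alpha(c)$ is

$$B(\pi)=\mathbb E h+\frac c2\,\mathbb E\min(h,h').\tag{2}$$

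The solution supported on $\{0,1\}$ gives $(2W+W^2)/(2c)$, where $We^W=c$. Leaf removal proves this value correct for $c\le e$ [6]. For $c>e$, cavity calculations find this solution unstable [7], and solutions with fractional fields must also be considered.

Barthel and Hartmann [8] examined the ground states numerically. They found $K$ close to one for $c<e$, and slow, apparently logarithmic growth for $c>e$. They also studied the *hard-core lattice gas*, in which $I$ has weight $e^{\mu|I|}$, through the matrix $C_{uv}=\langle S_uS_v\rangle$, where $S_v=\pm1$ records whether $v$ is covered. Extensive eigenvalues of $C$ are interpreted as independent pure states [9]. Their data indicated an extensive second eigenvalue well above $e$, and left the third undecided.

The closest rigorous results concern other regimes. For large $c$, independent sets well below the maximum size split into exponentially many clusters [10]. For random regular graphs, the one-step RSB formula for the maximum is exact at large degree [11], and numerically optimized bounds improve on it at small degree [12]. Chen and Guo [13] obtained a polynomial bound on the number of ground-state clusters, defined by overlap, when the mean degree is $N^\delta$ with $0<\delta<1/3$. Their argument needs different clusters to be almost disjoint. This fails at fixed $c$, where all ground states share, for example, the isolated vertices.

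We prove the following two results, which to our knowledge are new.

**(A)** *For every $c>0$ and $\varepsilon>0$ there is $\gamma>0$ such that whp*

$$K_\gamma(G)\le e^{\varepsilon N}.\tag{3}$$

**(B)** *Let $c>e$. Every solution $\pi$ of Eq. (1) satisfies*

$$\bar\alpha(c)<B(\pi).\tag{4}$$

*Moreover, there is $\mu_0(c)$ such that, for every $\mu\ge\mu_0(c)$ and every $k\ge1$, the $k$th largest eigenvalue of $C$ satisfies*

$$\lim_{\varepsilon\to0}\ \limsup_{N\to\infty}\ \Pr\big(\lambda_k(C)\le\varepsilon N\big)=0.\tag{5}$$

Thus the ground-state complexity always vanishes, and the formula of Ref. [5] is exact if and only if $c\le e$.

Section II develops the tools. Section III proves (A) and then (B), and Sec. IV lists what remains open. The Appendix gives sharper information on $K$ for $c\le e$.

## II. Methods for describing ground states

We use two standard properties of $G$. First, for every $b>0$ there is $\Delta$ such that whp the vertices of degree above $\Delta$, together with their neighbors, number at most $bN$. Second, for fixed $g$, the number of vertices on or adjacent to cycles of length at most $g$ is bounded in probability. In particular, the maximum number $\kappa$ of vertex-disjoint cycles is $o(N)$ whp.

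### A. Frames

We first give each cluster a representative that reacts only locally to a change of the graph. The construction is a truncated form of the coarsening in Ref. [11]. Related descriptions by frozen vertices and unfrozen pairs appear in Refs. [7, 13, 14].

Let $M$ be a matching with vertex set $V(M)$, and write $u'$ for the partner of $u$. For each edge $uw\notin M$ inside $V(M)$, draw the arrows $u\to w'$ and $w\to u'$. Let $t(u)\le\infty$ be the supremum of the lengths of directed walks starting at $u$.

Fix integers $\Delta$ and $R$. A *frame* is a triple $F=(X,S,M)$, with $X$, $S$ and $V(M)$ disjoint, such that:

1. $G-X$ has maximum degree at most $\Delta$;
2. no vertex of $S$ has a neighbor in $S\cup V(M)$;
3. every vertex outside $X\cup S\cup V(M)$ has at least two neighbors in $S$;
4. every edge of $M$ has an endpoint $u$ with $t(u)\le R$.

The arrows of a frame contain no directed cycle. Indeed, a cycle through $u$ gives a reversed cycle through $u'$, contrary to condition 4.

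A *state* of $F$ is an independent set consisting of $S$ and one endpoint of each edge of $M$. Let $I_F$ consist of $S$ and, from each pair, the endpoint with smaller $t$, with ties broken by vertex label. Frames have four properties.

**(F1)** *$I_F$ is a state, and all states of $F$ lie in one cluster.*

If two chosen endpoints $u,w$ were adjacent, then $t(u)>t(w')\ge t(w)>t(u')\ge t(u)$. So $I_F$ is a state.

Given another state $J$, take $u\in I_F\setminus J$ with minimal $t(u)$. A neighbor $w\ne u'$ of $u$ in $J$ would give $w'\in I_F\setminus J$ with $t(w')<t(u)$. Hence we can slide $u'$ to $u$, and repeating this leads to $I_F$.

**(F2)** *If two frames have the same $X$, and their sets $I_F$ are connected by slides in $G-X$, then the frames coincide.*

Call a set *rigid* if no vertex of $G-X$ has exactly one neighbor in it. Unions of rigid sets are rigid, so every independent set has a largest rigid subset. A slide in $G-X$ cannot move a vertex of that subset. Since slides are reversible, they preserve it.

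We claim that the largest rigid subset of $I_F$ is $S$. The set $S$ is rigid by conditions 2 and 3. If $S\subsetneq U\subset I_F$, choose $u\in U\setminus S$ that receives no arrow from $U\setminus S$. Then $u$ is the only neighbor of $u'$ in $U$, so $U$ is not rigid.

The two frames therefore share $S$. They also share $V(M)$, which is the set of vertices outside $X\cup S$ with no neighbor in $S$. Two different perfect matchings of this set would give an alternating cycle, and hence a cycle of arrows.

**(F3)** *There is $L_0=L_0(\Delta,R)\ge1$ such that, for every frame $F$ and vertex $v$, some frame $\tilde F$ has $v\in\tilde X$ and $|\tilde X|+|I_F\triangle I_{\tilde F}|\le|X|+L_0$.*

If $v\in S$, move $v$ and its at most $\Delta$ neighbors outside $X$ into $X$. If $v\notin S\cup V(M)$, move only $v$.

If $v\in V(M)$, move $v$ and $v'$. No value of $t$ increases. The choice in each pair depends only on the values $\min(t,R+1)$. These change only at vertices with a directed walk of length at most $R+1$ to $v$ or $v'$, and there are at most $2(\Delta+1)^{R+1}$ of those.

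**(F4)** *For every $\delta>0$ there are $\Delta$, $R$ and $\gamma_0>0$ such that whp every independent set $I$ with $|I|\ge\alpha(G)-\gamma_0N$ is a state of a frame with $|X|\le\delta N$.*

Take $R=\lceil3/\delta\rceil$. Let $Y$ contain the vertices of degree above $\Delta$, the vertices on cycles of length at most $4R+1$, and all their neighbors. For large $\Delta$, whp $|Y|\le\delta N/3$. The graph $G_0=G-(Y\setminus I)$ contains $I$, has maximum degree at most $\Delta$, and has no cycle of length at most $4R+1$.

Start from $S_0=I$. Let $A_j$ be the set of vertices of $G_0$ with exactly one neighbor in $S_{j-1}$, and obtain $S_j$ by deleting those neighbors from $S_{j-1}$. Give each deleted vertex $u$ the *level* $j$ and an adjacent partner $u'\in A_j$. The sets $A_j$ are disjoint, and the partners are distinct. Every neighbor of $u'$ in $I$ other than $u$ has lower level than $u$.

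Choose $r<R$ with $|A_{r+1}|\le N/R$, and let $M$ consist of the pairs of level at most $r$. Let $Q$ be the set of vertices of $G_0$ outside $I\cup V(M)$ with no neighbor in $S_r$. Put

$$X=(Y\setminus I)\cup A_{r+1}\cup Q .$$

Then $(X,S_r,M)$ satisfies conditions 1–3. It satisfies condition 4 because an arrow from a vertex of $I$ leads to a vertex of $I$ of higher level. The set $I$ is a state of this frame.

It remains to bound $|Q|$. For $w\in Q$, let $B_w$ be the smallest set that contains $w$ and, with each member, the partners of all its neighbors in $I$. Each member is joined to $w$ by an even walk of length at most $2r$. An edge inside $B_w$ would therefore create a short odd cycle, so $B_w$ is independent.

The set $B_w$ has exactly $|B_w|-1$ neighbors in $I$. Exchanging them for $B_w$ enlarges $I$ by one. Exchanges at vertices of $Q$ whose mutual distances in $G_0$ exceed $4R+2$ can be made together. Hence $|Q|\le(\Delta+1)^{4R+2}\gamma_0N$, which is at most $\delta N/3$ for small $\gamma_0$.

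### B. Templates

A *template* is any matching $M^*$ together with any set $S^*\subset V\setminus V(M^*)$. The *defects* of an independent set $I$ are the edges of $M^*$ that miss $I$ and the vertices of $(I\triangle S^*)\setminus V(M^*)$. A template has at most $N$ possible defects. The numbers of defects of $I$ and $J$ differ by at most $|I\triangle J|$.

**(T)** *Given a template, a set $X$ and a set of defects, there are at most $2^\kappa$ frames with this $X$ for which $I_F$ has exactly these defects.*

Let $M'$ consist of the edges of $M^*$ that are not defects, and let primes now refer to $M'$. The independent sets of $G-X$ with the given defects agree outside $V(M')$ and contain one endpoint of each edge of $M'$.

Fix a maximal family of vertex-disjoint $M'$-alternating cycles. On each cycle, such a set has one of two patterns. By (F2), it suffices to connect by slides any two of these sets $J\ne J'$ that agree on all the cycles.

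Suppose every $u\in J'\setminus J$ has a neighbor $w\ne u'$ in $J$. Then $w'\in J'\setminus J$, and iterating $u\mapsto w'$ produces an alternating cycle in $J\triangle J'$. This contradicts maximality. So for some $u\in J'\setminus J$ we can slide $u'$ to $u$. This keeps the defects and brings $J$ closer to $J'$, which proves (T).

### C. Pinning the hard-core lattice gas

We need the pinning lemma [15], whose short proof we recall. Let $\nu$ be a law on $\{0,1\}^V$, which we identify with the subsets of $V$. Choose $\ell$ uniformly from $\{0,\dots,m-1\}$, and let $P$ consist of $\ell$ independent uniform vertices. Let $\tau$ be the restriction to $P$ of a sample from $\nu$, and let $\nu^\tau$ be the conditional law.

**(P1)** *For $j$ further independent uniform vertices, the expected total variation distance between the joint law of their spins under $\nu^\tau$ and the product of its marginals is at most $j/\sqrt m$.*

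Let $H_\ell\in[0,\ln2]$ be the mean entropy of a random spin given $\ell$ random spins. It decreases with $\ell$. The mean relative entropy between the two laws is $\sum_{i<j}(H_\ell-H_{\ell+i})$. Its average over $\ell$ is at most $j^2/m$, and Pinsker's inequality gives (P1).

Coja-Oghlan and Perkins used pinning to derive the cavity equations [16]. We need those equations only up to constant factors, and this lets us treat arbitrary Lipschitz perturbations.

Call a function $f(G,I)$ of a graph on $V$ and a subset of $V$ *$L$-Lipschitz* if it changes by at most $L$ when one vertex is added to $I$, and also when the edges at one vertex are changed arbitrarily. On the independent sets of $G$, define

$$\nu(I)=Z^{-1}e^{\mu|I|-f(G,I)}.\tag{6}$$

**(P2)** *Given $c,L,a>0$, there is $\mu>0$ with the following property. For any $L$-Lipschitz $f$, whp there is a list of at most $2^{\sqrt N}$ templates such that, with $\nu$-probability at least $1/2$, the set $I$ has at most $aN$ defects for some listed template.*

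Put $b=a/16$. Choose $\Delta'$ so that whp the vertices of degree above $\Delta'$ and their neighbors number at most $bN$. Pin $\nu$ with $m=\lfloor\sqrt N\rfloor$. The proof has three steps.

*Most neighborhoods decouple.* Let $G_v$ be $G$ without the edges at $v$. Let $\nu_v$ be the law proportional to $e^{\mu|I|-f(G_v,I)}$ on the independent sets of $G-v$. It is independent of $\partial v$, and it agrees with $\nu(\,\cdot\mid v\notin I)$ up to factors $e^{\pm2L}$. For $v\notin P$ we therefore have

$$\nu(\tau)\le(1+e^{\mu+L})\,e^{2L}\,\nu_v(\tau).\tag{7}$$

Call $v$ *good* if $v\notin P$, $|\partial v|\le\Delta'$, and the law of the spins on $\partial v$ under $\nu_v^\tau$ is within $N^{-1/8}$ in total variation of the product of its marginals.

Given its size, $\partial v$ is a uniform subset of $V\setminus\{v\}$. Apply (P1) to $\nu_v$, then Markov's inequality and Eq. (7). For fixed $\mu$, the expected number of vertices of degree at most $\Delta'$ that are not good is $o(N)$.

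Hence whp $G$ and $P$ have the following property. For a set of $\tau$ of probability at least $3/4$, all but $2bN$ vertices are good and have only good neighbors. Fix such a $\tau$ and put $\rho=\nu^\tau$.

*The unfrozen vertices carry a fractional matching.* Define

$$p_v=\rho(v\in I),\qquad w_v=\min(p_v,1-p_v),\qquad s_{uv}=1-p_u-p_v .$$

For an edge $uv$, the number $s_{uv}$ is the probability that $I$ misses it. Call $v$ *active* if it is good and $w_v\ge b/2$. In this step, $O(1)$ depends on $b,L,\Delta'$ but not on $\mu$.

Let $v$ be active. Adding $v$ to a set that misses $\partial v$ multiplies its weight by $e^{\mu+O(1)}$, so

$$\frac{p_v}{1-p_v}=e^{\mu+O(1)}\,\nu_v^\tau(I\cap\partial v=\emptyset).$$

The left side is $e^{O(1)}$. Since $\mu$ is fixed, the error $N^{-1/8}$ is negligible for large $N$, and

$$\prod_{u\in\partial v}\nu_v^\tau(u\notin I)=e^{-\mu+O(1)}.$$

Also $s_{uv}=(1-p_v)\,\rho(u\notin I\mid v\notin I)=e^{O(1)}\nu_v^\tau(u\notin I)$. Thus there is $L_1$, independent of $\mu$, with

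$$\Big|\sum_{u\in\partial v}\ln\frac1{s_{uv}}-\mu\Big|\le L_1.\tag{8}$$

Put $x_{uv}=\ln(1/s_{uv})/(\mu+L_1)$ on edges with two active endpoints, and $x_{uv}=0$ elsewhere. By Eq. (8), $x(v):=\sum_ux_{uv}\le1$ for all $v$. So $x$ is a fractional matching.

Suppose that $v$ and its neighbors are good and that $w_v\ge b$. An inactive neighbor $u$ has $s_{uv}\ge|w_v-w_u|\ge b/2$. For large $\mu$ we get

$$x(v)\ge\frac{\mu-L_1-\Delta'\ln(2/b)}{\mu+L_1}\ge1-b .$$

Since $s\ln(1/s)\le1$, we also have $\sum_{uv}s_{uv}x_{uv}\le\Delta'N/\mu\le bN$ for large $\mu$. Together these give

$$\sum_vw_v\big(1-x(v)\big)+\sum_{uv}s_{uv}x_{uv}\le3bN.\tag{9}$$

*Rounding.* The left side of Eq. (9) is affine in $x$, so it is minimized at an extreme point of the fractional matching polytope. Such a point consists of edges of weight 1 and odd cycles of weight $1/2$, all vertex-disjoint [17].

Replace each odd cycle by a uniformly random maximum matching of it. Each edge of the cycle is used with probability at most $1/2$, and one vertex is missed. Hence some matching $M^*$ makes the left side of Eq. (9) at most $3bN+\kappa/2\le4bN$.

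With $S^*=\{v\notin V(M^*):p_v>1/2\}$, this quantity is exactly the mean number of defects under $\rho$. So with $\rho$-probability at least $3/4$ there are at most $16bN=aN$ defects. There are at most $2^m$ values of $\tau$, and $(3/4)^2>1/2$. This proves (P2).

## III. Clustering results

### A. Counting the clusters defined by Hamming distance

The ordinary lattice gas weights a cluster by its size, so it could overlook exponentially many small clusters. To prove (A), we perturb it so that it favors the representatives $I_F$.

Fix $a\in(0,1/4)$ and take $\Delta,R,\gamma_0$ from (F4) with $\delta=a^2$. Define

$$f(G,I)=\frac1a\,\min_F\big(|X|+|I\triangle I_F|\big),$$

where $F$ runs over the frames of $G$. The frame $(V,\emptyset,\emptyset)$ always exists.

A frame with $v\in X$ remains a frame, with the same $I_F$, when the edges at $v$ are changed. By (F3), $f$ is therefore $(L_0/a)$-Lipschitz. Take $\mu$ from (P2) and put $\gamma=\min(\gamma_0,a/\mu)$. We now bound $Z$ in Eq. (6) from both sides.

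By (F4) and (F1), each cluster counted by $K_\gamma$ contains a set $I_F$ with $f(G,I_F)\le aN$. Hence whp

$$Z\ge K_\gamma(G)\,e^{\mu\alpha(G)-2aN}.\tag{10}$$

By (P2), at least half of $Z$ comes from sets with at most $aN$ defects for a listed template. Those with $f>N$ contribute at most $(2/e)^Ne^{\mu\alpha(G)}$ in total. Every other such set is within distance $aN$ of some $I_F$, where $|X|\le aN$ and $I_F$ has at most $2aN$ defects.

To specify such a set, choose the template, the set $X$, the defects of $I_F$, the frame $F$, and the difference $I\triangle I_F$. Each of the three subsets has at most $e^{H_2(2a)N}$ possibilities, where $H_2$ is the binary entropy function with natural logarithms. By (T), the frame then has at most $2^\kappa$ possibilities. Thus whp

$$Z\le2e^{\mu\alpha(G)}\Big(1+2^{\sqrt N+\kappa}\,e^{3H_2(2a)N}\Big).\tag{11}$$

Equations (10) and (11) give

$$N^{-1}\ln K_\gamma(G)\le2a+3H_2(2a)+o(1).$$

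Taking $a$ small proves (A).

### B. Instability of all replica-symmetric solutions

We prove Eq. (4) by perturbing an interpolation bound. This strategy has been used for other models [18]. The difficulty here is that $\pi$ is an unknown solution of Eq. (1).

*The interpolation bound.* A *survey* is a probability measure $\eta$ on $[0,1]$. For $y>0$ put

$$U_y(\eta_1,\dots,\eta_d)=\frac1y\ln\int e^{y(1-\sum_i s_i)_+}\prod_i\eta_i(ds_i),$$

$$E_y(\eta,\eta')=-\frac1y\ln\int e^{-y\min(s,s')}\,\eta(ds)\,\eta'(ds').$$

For surveys drawn independently from any law $\zeta$, we have

$$\bar\alpha(c)\le\mathcal B_y(\zeta):=\mathbb EU_y+\frac c2\,\mathbb EE_y.\tag{12}$$

This is a zero-temperature form of the bound in Ref. [2], and we include its derivation.

For $t\in[0,1]$, take a Poisson($tcN/2$) number of edges with independent uniform endpoints, where a loop forbids its vertex. Add a Poisson($(1-t)cN$) number of marks. Each mark has a uniform vertex, a survey drawn from $\zeta$, and a value drawn from that survey.

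Let $\mathcal A$ be the maximum, over independent sets $I$, of $|I|$ minus the values of the marks on $I$. Put $\Phi(t)=(yN)^{-1}\mathbb E\ln\mathbb E'e^{y\mathcal A}$, where $\mathbb E'$ averages over the values only. Then $\Phi(0)=\mathbb EU_y$ and $\Phi(1)=\bar\alpha(c)+o(1)$.

Let $g_u\in[0,1]$ be the decrease of $\mathcal A$ when $u$ is forbidden. A new edge $uv$ lowers $\mathcal A$ by $\min(g_u,g_v)$. A new mark of value $s$ at $u$ lowers it by $\min(g_u,s)$. Writing $\langle\cdot\rangle$ for $\mathbb E'$ tilted by $e^{y\mathcal A}$, we get

$$\Phi'(t)=\frac c{2y}\,\mathbb E\ln\big\langle e^{-y\min(g_u,g_v)}\big\rangle-\frac cy\,\mathbb E\ln\Big\langle\int e^{-y\min(g_u,s)}\eta(ds)\Big\rangle .$$

Expand each logarithm around 1, and use

$$1-e^{-y\min(s,s')}=\int_0^1\mathbf 1_{r<s}\,\mathbf 1_{r<s'}\,ye^{-yr}dr .$$

With independent replicas $g^1,\dots,g^n$ under $\langle\cdot\rangle$, set

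$$x_n=\frac1N\sum_u\prod_{j\le n}\mathbf 1_{r_j<g_u^j},\qquad z_n=\mathbb E\prod_{j\le n}\eta\big((r_j,1]\big).$$

The result is

$$\Phi'(t)-\frac c2\,\mathbb EE_y=-\frac c{2y}\sum_{n\ge1}\frac1n\int\mathbb E\big\langle(x_n-z_n)^2\big\rangle\prod_{j\le n}ye^{-yr_j}dr_j\le0 .$$

Integration over $t$ proves Eq. (12).

Now let $\pi$ solve Eq. (1), and regard it as a law on the point surveys $\delta_h$. Then $\mathcal B_y(\pi)=B(\pi)$, so $\bar\alpha(c)\le B(\pi)$.

*An unstable direction.* We first show that

$$c\,\bar\alpha(c)>\frac32\qquad\text{for }c>e.\tag{13}$$

The first $\lfloor eN/c\rfloor$ vertices induce a random graph whose connectivity tends to $e$. Since $\bar\alpha(e)=3/(2e)$ [6], they contain an independent set of size $3N/(2c)-o(N)$. The isolated vertices of $G$ among the rest add a positive fraction of $N$, which gives Eq. (13).

Extend functions in $L^2[0,1]$ by zero, and define

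$$(\mathsf H\psi)(t)=c\,\mathbb E\,\psi(h-t),\qquad 0\le t\le1 .$$

The operator $\mathsf H$ is bounded and symmetric, and it preserves positivity. Since $\mathsf H1(t)=c\Pr(h>t)$ almost everywhere,

$$\frac32<cB(\pi)=(1,\mathsf H1)+\frac12\|\mathsf H1\|^2\le\|\mathsf H1\|+\frac12\|\mathsf H1\|^2 .$$

Hence $\|\mathsf H1\|>1$. By symmetry and positivity, some $\psi\ge0$ then satisfies

$$(\psi,\mathsf H\psi)>\|\psi\|^2.\tag{14}$$

Next consider the support of $\pi$. The cases $d=0,1,2$ of Eq. (1) show that it contains 1 and is closed under $s\mapsto1-s$ and $(s,s')\mapsto(1-s-s')_+$. It is therefore closed under nonnegative differences. Being a closed set, it is either a lattice $\{0,1/n,\dots,1\}$ or all of $[0,1]$.

In the lattice case, the functions constant on the $n$ cells form an $\mathsf H$-invariant space containing 1. So we may take $\psi$ in Eq. (14) to be such a function. In the other case, we may take $\psi$ continuous with compact support in $(0,1)$.

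*The perturbation.* Let $\xi$ be a finite signed measure on surveys, of total mass zero. Expanding the Poisson average and using Eq. (1) gives

$$\mathcal B_y(\pi+r\xi)=B(\pi)+\frac{cr^2}2\,Q_y(\xi)+O(r^3),\tag{15}$$

where

$$Q_y(\xi)=\iint\Big[\frac cy\,\mathbb E\ln\int e^{y(h-s-s')_+}\eta(ds)\eta'(ds')+E_y(\eta,\eta')\Big]\xi(d\eta)\,\xi(d\eta').$$

The terms linear in $r$ cancel because $(h-s)_+=h-\min(h,s)$.

For an interval $A=[a_1,a_2]$ with endpoints in the support of $\pi$, let $\xi_A$ give mass 1 to the survey $(\delta_{a_1}+\delta_{a_2})/2$ and mass $-1/2$ to each of the surveys $\delta_{a_1}$ and $\delta_{a_2}$. We take a finite sum $\xi=\sum_A\omega_A\xi_A$ with $\omega_A\ge0$.

For a bounded variable $\chi$, the quantity $y^{-1}\ln\mathbb Ee^{y\chi}$ equals the mean plus $y/2$ times the variance, up to $O(y^2)$. On the four corners of $A\times A'$, write

$$\chi=\chi_0+\chi_1\sigma+\chi_2\sigma'+\chi_3\sigma\sigma',\qquad\sigma,\sigma'=\pm1 .$$

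On integrating against $\xi_A\otimes\xi_{A'}$, the means cancel and the variances add up to $-\chi_3^2$.

For $\chi=\min(s,s')$ we have $4\chi_3=|A\cap A'|$. For $\chi=(h-s-s')_+$ we have $4\chi_3=|A\cap(h-A')|$. Therefore

$$Q_y(\xi)=\frac y{32}\sum_{A,A'}\omega_A\omega_{A'}\Big[|A\cap A'|^2-c\,\mathbb E|A\cap(h-A')|^2\Big]+O(y^2).\tag{16}$$

In the lattice case, let $A$ run over the cells and let $\omega_A$ be the value of $\psi$ on $A$. The sum in Eq. (16) equals $[\|\psi\|^2-(\psi,\mathsf H\psi)]/n$, which is negative.

In the other case, give the intervals $[t,t+\ell]$ the weight $\psi(t)\,dt$. As $\ell\to0$, the corresponding integral is

$$\frac{2\ell^3}3\Big[\|\psi\|^2-(\psi,\mathsf H\psi)+o(1)\Big].$$

It is negative for small $\ell$, and so is a sufficiently fine Riemann sum.

In both cases we can now fix $y>0$ with $Q_y(\xi)<0$. In the negative part of $\xi$, replace each atom by the same mass of $\pi$ conditioned on a small neighborhood of that endpoint. By continuity, $Q_y(\xi)$ stays negative.

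After this replacement, $\pi+r\xi$ is a probability law for small $r>0$. Equations (12) and (15) give Eq. (4).

### C. Extensive eigenvalues of the correlation matrix

We prove Eq. (5) by contradiction. If only finitely many eigenvalues were extensive, the cavity equations would close and produce a solution of Eq. (1) that violates Eq. (4).

Fix $\mu$. Let $\nu$ be the unperturbed lattice gas, and let $\Gamma$ be the covariance matrix of its occupation numbers. Then $C\succeq4\Gamma$. If Eq. (5) fails for some $k$, there are a subsequence and $\varepsilon_N\to0$ along which the event

$$\mathcal E=\{\lambda_{k+1}(\Gamma)\le\varepsilon_NN\}$$

has probability bounded away from zero. Define

$$\Psi(p_1,\dots,p_d)=\frac{e^\mu\prod_i(1-p_i)}{1+e^\mu\prod_i(1-p_i)} .$$

For a law $\theta$ on $[0,1]$, let $\mathsf T\theta$ be the law of $\Psi$ with $d$ independent arguments of law $\theta$. The function $\Psi$ is $e^\mu$-Lipschitz in each argument, so $\mathsf T$ is Lipschitz in the Wasserstein distance.

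*We claim that $\mathsf T$ has a fixed point with mean at most $\bar\alpha(c)$.*

Pin $\nu$, with $m\to\infty$ so slowly that $m\le\sqrt N$ and $2^m\varepsilon_N\to0$. Let $p$ be the vector of marginals of $\nu^\tau$. For any vector $q\in[0,1]^V$, write $\theta_q$ for the empirical law of its entries.

Fix $n$ and delete $n$ uniformly chosen vertices $v_1,\dots,v_n$, obtaining $G'$. Whp they avoid $P$, are nonadjacent and have disjoint neighborhoods. Let $\nu'$, $\Gamma'$ and $p'$ be the corresponding objects for $G'$, with the same $\tau$ and with the deleted spins set to zero.

Put $\Lambda=(1+e^\mu)^n$. On the vertices of $G'$, the law $\nu$ is $\nu'$ reweighted by a factor in $[1,\Lambda]$ that depends only on the spins in $\bigcup_i\partial v_i$. In particular $\nu(\tau)\le\Lambda\nu'(\tau)$.

So for fixed $n$, we may show that an event has vanishing probability by drawing $\tau$ from $\nu'$. The neighborhoods $\partial v_i$ are then independent of $(G',P,\tau)$. Up to $o(1)$ in total variation, they are independent samples of Poisson($c$) many uniform vertices.

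Apply (P1) to $\nu'$, for these neighbors and one further uniform vertex. Their spins are asymptotically independent under $\nu'^{\,\tau}$. Carrying out the reweighting gives, in probability,

$$p_{v_i}=\Psi(p'_w:w\in\partial v_i)+o(1),\qquad\frac1N\sum_u|p_u-p'_u|=o(1).\tag{17}$$

We now use the assumption on the eigenvalues. Since $\nu'\le\Lambda\nu$, we have $\Gamma'\preceq\Lambda\Gamma$. Thus $\mathcal E$ implies the event $\mathcal E'=\{\lambda_{k+1}(\Gamma')\le\Lambda\varepsilon_NN\}$, which depends only on $G'$.

Let $\bar p$ be the mean of $\nu'$, and let $e_1,\dots,e_k$ be orthogonal leading eigenvectors of $\Gamma'$, each of length $\sqrt N$. Write

$$p'=\bar p+\sum_{j\le k}z_je_j+r,\qquad r\perp e_1,\dots,e_k .$$

Then $|z|\le1$. Fix $G'\in\mathcal E'$ and $P$, and draw $\tau$ from $\nu'$. The vector $r$ has mean zero and takes at most $2^m$ values. Since $p'$ is a conditional mean, its covariance is dominated by $\Gamma'$. The covariance of $r$ thus has rank at most $2^m$ and norm at most $\Lambda\varepsilon_NN$. Hence $\mathbb E|r|^2=o(N)$.

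On $\mathcal E$ we may therefore replace $p'$ in Eq. (17) by $q(z)$, the vector $\bar p+\sum_jz_je_j$ with its entries truncated to $[0,1]$.

Let $\phi$ be a 1-Lipschitz function on $[0,1]$. Given $G'$, and with the Poisson neighborhoods, the functions

$$z\mapsto\phi\big(\Psi(q_w(z):w\in\partial v_i)\big),\qquad i=1,\dots,n,$$

are independent and bounded, with mean $\int\phi\,d\mathsf T\theta_{q(z)}$. Their Lipschitz constants have mean at most $cke^\mu$.

Apply Chebyshev's inequality on a finite net of the unit ball of $\mathbb R^k$. It shows that the supremum over $|z|\le1$ of the difference between their average and their mean tends to zero in probability as $n\to\infty$, uniformly in $N$ and $G'$. This statement does not involve $\tau$, so no factor $\Lambda$ is lost in using it.

Finally, the $v_i$ were chosen independently of $(G,P,\tau)$. So $n^{-1}\sum_i\phi(p_{v_i})$ differs from $\int\phi\,d\theta_p$ by $O(n^{-1/2})$ in mean. Letting $N\to\infty$ and then $n\to\infty$, we obtain

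$$\mathbf 1_{\mathcal E}\,\Big|\int\phi\,d\theta_p-\int\phi\,d\mathsf T\theta_p\Big|\to0\quad\text{in probability.}$$

The mean of $\theta_p$ is at most $\alpha(G)/N$, and $\Pr(\mathcal E)$ is bounded away from zero. We can thus choose realizations along which $\alpha(G)/N\to\bar\alpha(c)$ and the difference tends to zero for a countable dense set of $\phi$. Any weak limit point of $\theta_p$ proves the claim.

*Passage to large $\mu$.* Suppose Eq. (5) fails for arbitrarily large $\mu$, with $k$ allowed to depend on $\mu$. For each such $\mu$, let $p$ now be a random variable whose law is the fixed point just found. Put $h=-\mu^{-1}\ln(1-p)$ and $\Sigma=h_1+\dots+h_d$, with $h_i$ independent copies of $h$. In law,

$$h=\frac1\mu\ln\big(1+e^{\mu(1-\Sigma)}\big),\qquad p=\frac1{1+e^{-\mu(1-\Sigma)}}.\tag{18}$$

The first expression is within $(\ln2)/\mu$ of $(1-\Sigma)_+$. So along a subsequence $\mu\to\infty$, the law of $h$ converges to a solution $\pi$ of Eq. (1).

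Write $\mathbb Ep=\mathbb E[p(1-\Sigma)]+\mathbb E[p\Sigma]$. By Eq. (18), the first term is at least $\mathbb E(1-\Sigma)_+-1/\mu$. For the second, we single out one term of the Poisson sum and then symmetrize in $h$ and $h'$:

$$\mathbb E[p\Sigma]=c\,\mathbb E\frac{h\,(e^{\mu h'}-1)}{e^{\mu h}+e^{\mu h'}-1}\ge\frac c2\,\mathbb E\Big[\min(h,h')\big(1-e^{-\mu\min(h,h')}\big)\Big].$$

The right side is at least $\frac c2\,\mathbb E\min(h,h')-c/(2\mu)$. Since $\mathbb Ep\le\bar\alpha(c)$, the limit gives $B(\pi)\le\bar\alpha(c)$. This contradicts Eq. (4) and completes the proof of (B).

## IV. Conclusion

The complexity of vertex cover vanishes at the ground-state energy for every connectivity, and it tends to zero as that energy is approached. The replica-symmetric description fails for all $c>e$, whichever solution of the cavity equation is used. At large $\mu$ the number of extensive eigenvalues is unbounded, which in that range settles the question about the third eigenvalue left open in Ref. [8].

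Our value of $\mu_0(c)$ is not explicit. We have also not proved two further suggestions of Ref. [8]: that $K$ diverges for fixed $c>e$, and that one step of RSB is insufficient there. The Appendix shows that at $c=e$ itself the growth of $K$ is faster than logarithmic.

## Appendix: Leaf removal does not change the number of clusters

Reference [8] shows that a tree has a single cluster. We extend this by showing that $K(G)$ equals the number of clusters of the *core*. The core is what remains after repeatedly deleting isolated vertices, and leaves together with their neighbors.

Isolated vertices do not affect $K$. Let $v_0$ be a leaf with neighbor $v$. Every ground state contains exactly one of the two, and restricts to a ground state of $G-v-v_0$. A slide either runs along $vv_0$ or is a slide of the restriction.

Conversely, every ground state of $G-v-v_0$ extends by $v_0$, and its slides remain possible. Every ground state of $G$ is at most one slide away from such an extension. So restriction is a bijection of clusters, and the statement follows by induction.

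The number $K$ is multiplicative over components. It equals 1 for an odd cycle and 2 for an even cycle. Known descriptions of the core now give two consequences.

For $c<e$, the core is whp a union of disjoint cycles, of total size bounded in probability. The numbers of cycles of lengths $\ell\ge3$ converge to independent Poisson variables with means $W^\ell/(2\ell)$ [19]. Hence $\log_2K$ converges in law to a Poisson variable with mean

$$-\tfrac14\big[\ln(1-W^2)+W^2\big].$$

For $c=e$ we use the theorem of Budzinski and Contat [20]. Given its degrees, the core is a configuration model conditioned to be simple, and whp its degrees are at most 5. In probability, its number $n_2$ of vertices of degree two is of order $N^{3/5}$, and its number $s$ of other half-edges is of order $N^{2/5}$.

In the configuration model, the expected number of components that are cycles of length $\ell$ is

$$\frac1{2\ell}\prod_{j=0}^{\ell-1}\frac{2(n_2-j)}{2n_2+s-2j-1}=\frac{1+o(1)}{2\ell},$$

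uniformly for $\ell\le N^{1/5-\varepsilon}$. The same product up to $\ell+\ell'-1$ gives $(1+o(1))/(4\ell\ell')$ for ordered pairs of distinct such components.

By Chebyshev's inequality, the number of even cycle components in this range is whp $(1/20-\varepsilon/4+o(1))\ln N$. Conditioning on simplicity preserves this, because with bounded degrees simplicity has probability bounded away from zero. Thus at $c=e$, whp,

$$K(G)\ge N^{(\ln2)/20-o(1)} .$$
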